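\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

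\title[Exact dimensionality in metric spaces]
{Exact dimensionality of hyperbolic measures in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Eckmann--Ruelle conjecture for Carnot--Carath\'eodory
distances: every hyperbolic ergodic measure of a smooth diffeomorphism
preserving a bracket-generating distribution is exact dimensional for
the associated distance. We obtain the same conclusion for damped wave
equations, whose linearizations are not compact, and for analytic maps
over nonarchimedean local fields.

These results follow from a Ledrappier--Young formula for bi-Lipschitz
maps of metric spaces. Its main hypothesis is that the logarithm of the
distance between nearby orbits is almost convex in time, and its proof
uses no invariant manifolds. The formula also gives the decay rate of
Bowen balls with any exponential profile of radii, including
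Thieullen's \(\alpha\)-entropy.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

A probability measure \(\mu\) on a metric space is exact dimensional if
\[
 \lim_{\rho\downarrow0}\frac{\log\mu(B(x,\rho))}{\log\rho}
\]
exists and is constant almost everywhere. The Hausdorff and packing
dimensions of \(\mu\) then agree. Young \cite{Young} proved that
hyperbolic ergodic measures of smooth surface diffeomorphisms have this
property. Its validity in higher dimension became known as the
Eckmann--Ruelle conjecture \cite{ER}. Hyperbolicity cannot be omitted,
by the examples of Ledrappier and Misiurewicz \cite{LM}.

For Riemannian distances the conjecture was solved in two steps.
Ledrappier and Young \cite{LY} showed that stable and unstable
conditional measures are exact dimensional, and expressed entropy
through exponents and transverse dimensions. Barreira, Pesin, and
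Schmeling \cite{BPS} then proved that the two conditional dimensions
add up to the dimension of the measure. For \(C^{1+\beta}\) regularity
see also Brown \cite{Brown}. Tong \cite{Tong} proved both results for
\(C^1\) diffeomorphisms whose Oseledets splitting is dominated.

All of these proofs pass through a flag of strong unstable manifolds.
They need holonomies that are Lipschitz, or H\"older with exponent
arbitrarily close to one. Exact dimensionality makes sense for any
distance, however, and a H\"older change of distance can destroy it.
For a diffeomorphism preserving a contact structure, or another
bracket-generating distribution, the natural distance is that of
Carnot and Carath\'eodory, and the Riemannian theory does not apply.

The obstacles are already visible in the Heisenberg group. The
automorphism \((x,y,z)\mapsto(e^2x,ey,e^3z)\) expands Euclidean
distances along the axes at the rates \(2,1,3\). It expands
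Carnot--Carath\'eodory distances at the rates \(2,1,\frac32\), so even
the order of the directions changes. Sliding along the fastest
direction can separate points at distance \(\rho\) to distance
\(\rho^{1/2}\). In Carnot groups of step at least three, moreover, no
homogeneous distance has the Besicovitch covering property \cite{LDR}.

This paper proves exact dimensionality for all Carnot--Carath\'eodory
distances on closed manifolds, including those of singular structures.
We isolate one property of pairs of orbits that suffices for the whole
dimension theory: as long as two orbits stay close, the logarithm of
their distance is almost a convex function of time. Under this
hypothesis and hyperbolicity we prove a Ledrappier--Young formula in an
arbitrary compact metric space of finite box dimension. The hypothesis
also holds for damped wave equations and over local fields. To our
knowledge, exact dimensionality of general hyperbolic measures was open
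in each of these three settings. We do not treat zero exponents, or
maps whose inverse is not Lipschitz.

\subsection{The dimension formula}

Let \((X,d)\) be a compact metric space of finite upper box dimension,
\(f\) a bi-Lipschitz homeomorphism of \(X\), and \(\mu\) an ergodic
invariant Borel probability measure with entropy \(h\). Balls are
closed. For \(x\neq y\) and \(k\in\Z\), put
\[
 \ell_k=\ell_k(x,y)=-\log d(f^kx,f^ky).
\]

A \emph{radius function} is a Borel function \(r:X'\to(0,1]\), defined
on an invariant Borel set of full measure, with
\(e^{-1}\leqslant (r\circ f)/r\leqslant e\). It plays the role of the
size of a Pesin chart. We say that \(y\neq x\) \emph{\(r\)-follows}
\(x\in X'\) on an interval if \(d(f^jx,f^jy)\leqslant r(f^jx)\) for
every integer \(j\) in that interval.

\begin{definition}
The measure \(\mu\) is \emph{metrically hyperbolic} if there are
\(\chi>0\) and a radius function \(r\) such that
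\begin{equation}\label{eq:H}\tag{H}
 \ell_k\geqslant\chi\min\{k,n-k\},\qquad 0\leqslant k\leqslant n,
\end{equation}
whenever \(y\) \(r\)-follows \(x\) on \([0,n]\). It has \emph{convex
separation} if for every \(\eps>0\) there are a radius function \(r\)
and a Borel function \(C:X'\to[0,\infty)\) such that
\begin{equation}\label{eq:C}\tag{C}
 \ell_k\geqslant\frac{n-k}n\,\ell_0+\frac kn\,\ell_n
 -\eps\min\{k,n-k\}-C(x)-C(f^nx)
\end{equation}
for \(0\leqslant k\leqslant n\), whenever \(n\geqslant1\) and \(y\)
\(r\)-follows \(x\) on \([0,n]\).
\end{definition}

For \(a<b\) and a continuous function \(\psi:[a,b]\to[0,\infty)\),
define the \emph{tube}
\[
 B_n^\psi(x)=\{y:\ d(f^kx,f^ky)\leqslant e^{-n\psi(k/n)}
 \text{ for all integers }k\in[an,bn]\}
\]
and the function
\[
 \psi^*(\lambda)=\max_{a\leqslant s\leqslant b}\bigl(\psi(s)+\lambda s\bigr).
\]
The \emph{backward rate} and \emph{forward rate} of a pair \((x,y)\)
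are \(\liminf_{n\to\infty}\ell_{-n}/n\) and
\(\liminf_{n\to\infty}\ell_n/n\). We write
\(\lambda^\pm=\max\{\pm\lambda,0\}\).

\begin{theorem}\label{thm:main}
Suppose that \(\mu\) is metrically hyperbolic and has convex
separation. There is a unique finite measure \(\gamma\), with compact
support in \(\R\setminus\{0\}\), having the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item The measure \(\mu\) is exact dimensional, and
\begin{equation}\label{eq:LY}
 \dim\mu=\gamma(\R),\qquad
 h=\int\lambda^+\,d\gamma=\int\lambda^-\,d\gamma .
\end{equation}
\item If \(\psi:[a,b]\to[0,\infty)\) is continuous, and positive on
\((a,b)\), then
\begin{equation}\label{eq:tube}
 \lim_{n\to\infty}-\frac1n\log\mu(B_n^\psi(x))=\int\psi^*\,d\gamma
 \quad\text{for almost every }x.
\end{equation}
\item Let \(\Sigma\subset\R\) be closed. Suppose that, for almost every
\(x\), all positive backward rates of pairs \((x,y)\) lie in \(\Sigma\)
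and all positive forward rates lie in \(-\Sigma\). Then \(\gamma\) is
supported on \(\Sigma\).
\end{enumerate}
\end{theorem}

When \(\gamma\) has finitely many atoms \(\lambda_i\), with masses
\(\gamma_i\), the formula \eqref{eq:LY} takes the familiar form
\(\dim\mu=\sum\gamma_i\) and \(h=\sum\lambda_i^+\gamma_i\).

\begin{remark}
Convex separation cannot be dropped. On \(\{0,1\}^\Z\), put
\(d(x,y)=e^{-\phi(n)}\), where \(n=\min\{|i|:x_i\neq y_i\}\). Choose
\(\phi\) with \(\phi(0)=0\) and increments in \(\{1,2\}\), so that
\(\phi(n)/n\) has no limit. The shift is bi-Lipschitz. The uniform
Bernoulli measure is metrically hyperbolic, but it is not exact
dimensional.
\end{remark}

Thieullen \cite{Th91} introduced the \(\alpha\)-entropy, the decay rate
of Bowen balls whose radius at time \(k\) is proportional to
\(e^{-\alpha k}\), and computed it for absolutely continuous measures.
Taking \(\psi(s)=\alpha s\) and \(\psi(s)=\alpha s+\theta\) on
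\([0,1]\), and letting \(\theta\downarrow0\), gives the following.

\begin{corollary}[\(\alpha\)-entropy]
Under the hypotheses of Theorem~\ref{thm:main}, for \(\alpha>0\),
\(0<\rho\leqslant1\), and almost every \(x\),
\[
 \lim_{n\to\infty}-\frac1n\log
 \mu\{y:d(f^kx,f^ky)\leqslant\rho e^{-\alpha k},\ 0\leqslant k\leqslant n\}
 =\int(\lambda+\alpha)^+\,d\gamma(\lambda).
\]
\end{corollary}

Hyperbolic ergodic measures of \(C^{1+\beta}\) diffeomorphisms of
closed Riemannian manifolds satisfy these hypotheses, with \(\gamma\)
carried by the Lyapunov exponents; see Section~\ref{sec:criterion}.
Thus Theorem~\ref{thm:main} also gives a proof of exact dimensionality
in the setting of \cite{BPS} without the stable manifold theorem.

\subsection{Applications}

Let \(M\) be a closed connected manifold, and let \(V_1,\dots,V_m\) be
smooth vector fields whose iterated brackets span every tangent space.
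The Carnot--Carath\'eodory distance between two points is the infimum
of \(\int|u(t)|\,dt\) over curves joining them with velocity
\(\sum u_i(t)V_i\). No rank is assumed constant. A diffeomorphism
\emph{preserves the structure} if it maps the \(C^\infty(M)\)-module
generated by the \(V_i\) onto itself. When the \(V_i\) span a
subbundle, this just means that \(Df\) preserves the subbundle.

\begin{theorem}[Carnot--Carath\'eodory distances]\label{thm:CC}
Let \(f\) be a \(C^\infty\) diffeomorphism preserving the structure,
and let \(\mu\) be an ergodic invariant probability measure with no
zero Lyapunov exponent. Then \(\mu\) is exact dimensional for the
Carnot--Carath\'eodory distance. Moreover, \eqref{eq:LY} and
\eqref{eq:tube} hold for this distance, with a finitely supported
measure \(\gamma\).
\end{theorem}

Next let \(\cH\) be a separable real Hilbert space, \(f\) a \(C^2\)
diffeomorphism between open subsets of \(\cH\), and \(X\) a compact set
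with \(f(X)=X\). Suppose that, for a constant \(0<c<1\),
\begin{equation}\label{eq:damped}
 D_xf=c\,U_x+K_x,\qquad U_x\text{ orthogonal},\quad K_x\text{ compact},
 \qquad x\in X.
\end{equation}
The Lyapunov exponents above \(\log c\) have finite multiplicities and
can accumulate only at \(\log c\) \cite{Th87,LL}. An ergodic measure is
hyperbolic if none of them is zero.

\begin{theorem}[Damped wave equations]\label{thm:wave}
Under \eqref{eq:damped}, every hyperbolic ergodic measure on \(X\) is
exact dimensional for the norm distance, and satisfies \eqref{eq:LY}
and \eqref{eq:tube}.
\end{theorem}

An example is the period map of the damped driven sine-Gordon equation
\[
 u_{tt}+2\nu u_t-u_{xx}+\sin u=F(x,t),\qquad u(0,t)=u(1,t)=0,
\]
where \(\nu>0\) and \(F\) is smooth and \(T\)-periodic in \(t\). Use the
variables \((u,u_t+\nu u)\in H^1_0\times L^2\). The linearized equation
is then generated by the sum of \(-\nu\), a skew-adjoint operator, and
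an operator factoring through the compact inclusion
\(H^1_0\subset L^2\). Duhamel's formula gives \eqref{eq:damped} with
\(c=e^{-\nu T}\).

\begin{theorem}[Local fields]\label{thm:padic}
Let \(\mathbb K\) be a nonarchimedean local field, \(f\) an analytic
diffeomorphism between open subsets of \(\mathbb K^N\), and \(X\) a
compact set with \(f(X)=X\). Every ergodic measure on \(X\) with no
zero Lyapunov exponent is exact dimensional. It satisfies \eqref{eq:LY}
and \eqref{eq:tube}, with \(\gamma\) carried by its Lyapunov exponents.
\end{theorem}

This covers polynomial automorphisms, such as the H\'enon maps studied
in \cite{ADP}.

\subsection{Related work}

Ben Ovadia and Rodriguez-Hertz \cite{BORH} introduced neutralized local
entropy and used it to bound the dimension of nonhyperbolic measures
from below. For constant \(\psi\) and hyperbolic measures of smooth
diffeomorphisms, the limit in \eqref{eq:tube} was computed by Dong and
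Qiao \cite{DQ}. Milnor \cite{Milnor} studied information as a function
of a region in space-time for cellular automata.

Exact dimensionality for non-Riemannian distances is known in conformal
situations, where there is only one rate of expansion. See Tanaka
\cite{Tanaka} for harmonic measures on Gromov boundaries, and Dufloux
\cite{Dufloux} for conditional measures on Heisenberg groups. For
affine iterated function systems see Feng \cite{Feng}. For stationary
measures on manifolds see Brown and Rodriguez Hertz \cite{BRH} and
Brown and Lee \cite{BL}. In infinite dimension, Li and Shu \cite{LiShu}
and Blumenthal and Young \cite{BY} characterized SRB measures by the
entropy formula.

\subsection{Outline of the proof}

Fix a generating partition. Let \(g(\kappa)\) be the entropy of the next
symbol, given the past symbols and the position of \(f^{-i}x\) to
precision \(e^{-\kappa i}\) for all large \(i\). This function decreases
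from \(h\) to \(0\), and it replaces the entropies along strong
unstable foliations. On the positive axis, \(\gamma\) is a limit of
discretizations of \(-dg(\kappa)/\kappa\).

Suppose that \(x\) is known to precision \(e^{-t}\) and that its symbols
are known up to time \(k\). By convexity, \(f^{k-i}x\) is then known to
precision about \(e^{-it/k}\). The next symbol should therefore cost at
most \(g(t/k)\). We turn this into an almost sure statement by the
comparison of conditional probabilities along orbits from
\cite[Section~5.2]{Tong}, which is proved in the form we need in
Section~\ref{sec:info}. The resulting estimate is in
Section~\ref{sec:partitions}. Summing it over \(k\) gives the lower
bound of Section~\ref{sec:lower}.

For the upper bound, in Section~\ref{sec:upper}, we raise \(\kappa\) in
small steps and estimate the information about the tube gained at each
step. This corresponds to the counting argument of
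\cite[Section~10]{LY}. Section~\ref{sec:formulas} combines the two time
directions and verifies the hypotheses in the applications. In the
sub-Riemannian case, convexity comes from the action of \(f\) on
functions vanishing to a fixed nonholonomic order.

\section{Preliminaries on conditional information}\label{sec:info}

All \(\sigma\)-algebras below are generated by countably many Borel
sets, so their conditional measures are carried by their atoms. We
write \(\cF(x)\) for the atom of \(x\), and identify a countable
partition with the \(\sigma\)-algebra it generates. For a countable
partition \(\cA\), put
\[
 I(\cA\mid\cF)(x)=-\log\mu(\cA(x)\mid\cF)(x),\qquad
 H(\cA\mid\cF)=\int I(\cA\mid\cF)\,d\mu.
\]
This information is finite almost everywhere and satisfies the chain
rule. It vanishes at almost every \(x\) with \(\cF(x)\subset\cA(x)\).

For sequences of functions, \(F_n\lesssim G_n\) means that
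\(\limsup(F_n-G_n)/n\leqslant0\) almost everywhere. We write
\(F_n\approx G_n\) if this holds in both directions.

The first lemma is a standard likelihood-ratio inequality; compare
\cite{AC}.

\begin{lemma}[Comparison]\label{lem:comparison}
Let \(\cG_0\subset\dots\subset\cG_m\) be \(\sigma\)-algebras. For
\(0\leqslant k<m\), let \(\cA_k\subset\cG_{k+1}\) be a countable
partition, and let \(q_k(\cdot,x)\) be a probability vector on
\(\cA_k\) that is \(\cG_k\)-measurable in \(x\). Then
\[
 \sum_kI(\cA_k\mid\cG_k)(x)\leqslant-\sum_k\log q_k(\cA_k(x),x)+t
\]
outside a set of measure at most \(e^{-t}\).
\end{lemma}
\begin{proof}
The function \(Z_k=q_k(\cA_k(x),x)\exp I(\cA_k\mid\cG_k)\) is
\(\cG_{k+1}\)-measurable, and its conditional expectation on \(\cG_k\)
is at most one. Hence \(\int\prod Z_k\,d\mu\leqslant1\). Apply Markov's
inequality.
\end{proof}

We use the lemma for data depending on \(n\), with \(t=2\log n\) and the
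Borel--Cantelli lemma. For \(m=1\) it gives
\begin{equation}\label{eq:monotone}
 I(\cA_n\mid\cG_n)\lesssim I(\cA_n\mid\cF_n)
 \qquad\text{if }\cF_n\subset\cG_n.
\end{equation}
If in addition \(\cD_n\) are countable partitions with
\(I(\cA_n\mid\cF_n\vee\cD_n)\approx0\), then
\begin{equation}\label{eq:processing}
 I(\cA_n\mid\cF_n)-I(\cA_n\mid\cG_n)
 \lesssim I(\cD_n\mid\cF_n)-I(\cD_n\mid\cG_n).
\end{equation}
Indeed, the chain rule gives
\begin{align*}
 I(\cA_n\mid\cF_n)&\approx I(\cD_n\mid\cF_n)-I(\cD_n\mid\cF_n\vee\cA_n),\\
 I(\cA_n\mid\cG_n)&\geqslant I(\cD_n\mid\cG_n)-I(\cD_n\mid\cG_n\vee\cA_n),
\end{align*}
and \eqref{eq:monotone} compares the last terms.

Let \(\cP\) be a countable partition of finite entropy. For an interval
\(J\subset\R\), put \(\cP_J=\bigvee_{k\in J\cap\Z}f^{-k}\cP\). The next
lemma is an abstract form of the argument in \cite[Section~5.2]{Tong}.

\begin{lemma}[Prediction]\label{lem:prediction}
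Let \(b<c\), let \(\cF_n\) be \(\sigma\)-algebras, \(\cS\) a countable
partition, and \(\Omega\) a Borel set. Suppose that, for every compact
interval \(J\subset(b,c)\), almost every \(x\), and all large \(n\),
\[
 (\cF_n\vee\cP_{(bn,k]})(x)\subset(f^{-k}\cS)(x)
 \quad\text{whenever }k\in nJ\text{ and }f^kx\in\Omega.
\]
Then
\[
 I(\cP_{(bn,cn]}\mid\cF_n)\lesssim(c-b)n
 \Bigl(H(f^{-1}\cP\mid\cS)+\int_{X\setminus\Omega}I(f^{-1}\cP)\,d\mu\Bigr).
\]
\end{lemma}
\begin{proof}
For \(\lfloor bn\rfloor\leqslant k<\lfloor cn\rfloor\), put
\(\cG_k=\cF_n\vee\cP_{(bn,k]}\) and \(\cA_k=f^{-k-1}\cP\). By the chain
rule, the left side is \(\sum_kI(\cA_k\mid\cG_k)\).

If the \(\cG_k\)-conditional measure at \(x\) gives full mass to some
\(f^{-k}S\) with \(S\in\cS\), let
\(q_k(f^{-k-1}P,x)=\mu(f^{-1}P\mid S)\). Otherwise let it be
\(\mu(P)\). In the first case \(S=\cS(f^kx)\) almost surely. Therefore
\[
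 -\log q_k(\cA_k(x),x)\leqslant
 I(f^{-1}\cP\mid\cS)(f^kx)+I(f^{-1}\cP)(f^kx).
\]
For large \(n\), the second term can be omitted when \(k\in nJ\) and
\(f^kx\in\Omega\). Both terms are integrable. Apply
Lemma~\ref{lem:comparison} and Birkhoff's theorem, and let \(J\) exhaust
\((b,c)\).
\end{proof}

In particular, for \(b<c\),
\begin{equation}\label{eq:SMB}
 I(\cP_{(bn,cn]})\approx I(\cP_{(bn,cn]}\mid\cP_{(-\infty,bn]})
 \approx(c-b)\,n\,h_\mu(f,\cP).
\end{equation}
The second relation is Birkhoff's theorem. The first follows from
\eqref{eq:monotone} and Lemma~\ref{lem:prediction}, with \(\Omega=X\),
\(\cS=\cP_{[-L,0]}\), and \(L\to\infty\). By monotonicity in the
interval, \(I(\cP_{[bn,cn]})\) has the same asymptotics.

\section{Partitions and cone entropy}\label{sec:partitions}

Until the end of Section~\ref{sec:main-proof} we assume the hypotheses
of Theorem~\ref{thm:main}. Choose \(\Lambda\geqslant\chi\) such that
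\(f^{\pm1}\) are \(e^\Lambda\)-Lipschitz. Fix
\[
 0<\delta<\min\{1,\chi/20\},\qquad \eps=\delta^2.
\]
The minimum of two radius functions is a radius function. We may
therefore fix \(r\) and \(C\) for which both \eqref{eq:H} and
\eqref{eq:C} hold.

\subsection{Partitions at a given scale}

We use the random partitions of Calinescu, Karloff, and Rabani
\cite{CKR}.

\begin{lemma}[Small boundaries]\label{lem:padded}
There are a constant \(K\) and finite Borel partitions \(\cQ_t\),
\(t\geqslant0\), increasing in \(t\), with the following properties.
The partition \(\cQ_0\) is trivial, the atoms of \(\cQ_t\) have diameter
at most \(e^{-t}\) for \(t>0\), and
\[
 \mu\{x:B(x,e^{-t-u})\not\subset\cQ_t(x)\}\leqslant K(1+t)e^{-u/2},
 \qquad t,u\geqslant0.
\]
\end{lemma}
\begin{proof}
For an integer \(j\geqslant1\), choose an \(e^{-j}/4\)-dense set of \(N\)
centers, with \(1+\log N=O(j)\). Order the centers uniformly at random,
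and independently choose \(R\) uniformly in \([e^{-j}/4,e^{-j}/2]\).
Assign each point to the first center within distance \(R\). The atoms
have diameter at most \(e^{-j}\). Let \(\rho_j(x)\) be the distance from
\(x\) to the complement of its atom.

Fix \(x\) and \(\rho>0\). Label the centers \(z_1,\dots,z_N\) by
increasing distance from \(x\). Let \(z_i\) be the first center, in the
random order, with \(d(x,z_i)\leqslant R+\rho\). If
\(d(x,z_i)\leqslant R-\rho\), all of \(B(x,\rho)\) is assigned to
\(z_i\). Hence \(\rho_j(x)<\rho\) forces, for some \(i\), that
\(|d(x,z_i)-R|\leqslant\rho\) and that \(z_i\) precedes
\(z_1,\dots,z_{i-1}\). The probability of this is at most
\[
 \sum_{i=1}^N\frac{8\rho e^j}{i}=O(j\rho e^j).
\]
Thus \(\rho_j(x)^{-1/2}\) has expectation \(O(je^{j/2})\), uniformly in
\(x\). Fix a realization with \(\int\rho_j^{-1/2}\,d\mu=O(je^{j/2})\).
Let \(\cQ_t\) be the join of these realizations for
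\(1\leqslant j\leqslant\lceil t\rceil\). Summing the integrals and
applying Markov's inequality proves the lemma.
\end{proof}

For continuous \(\varphi:[a,b]\to[0,\infty)\), define the finite
partition
\[
 \cR_n^\varphi=\bigvee_{k\in[an,bn]}f^{-k}\cQ_{n\varphi(k/n)}.
\]
Suppose that \(\theta>0\) and that \(\psi\geqslant\varphi+\theta\)
wherever \(\varphi>0\). Lemma~\ref{lem:padded}, a union bound over
\(k\), and the Borel--Cantelli lemma give
\begin{equation}\label{eq:tube-cell}
 B_n^\psi(x)\subset\cR_n^\varphi(x)
 \quad\text{for almost every \(x\) and all large \(n\)}.
\end{equation}

\subsection{An adapted generator}

We follow Ma\~n\'e \cite{Mane}. Choose \(r_0>0\) and \(C_0<\infty\) so
that
\[
 E=\{x\in X':r(x)\geqslant r_0,\ C(x)\leqslant C_0\}
\]
has positive measure. After removing a null set from \(X'\), every orbit
in \(X'\) meets \(E\) infinitely often in both time directions. An
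integer \(m\) with \(f^mx\in E\) is called a \emph{visit}. By Birkhoff's
theorem, for almost every \(x\) and every nondegenerate interval \(J\),
the interval \(nJ\) contains a visit for all large \(n\).

For \(x\in E\), let \(\tau(x)\) be the larger of its first return times
to \(E\) under \(f\) and \(f^{-1}\). It is integrable by Kac's lemma.
Split \(\{\tau=j\}\) into \(e^{O(j)}\) sets of diameter at most
\(r_0e^{-(\Lambda+1)j}\). Together with \(X\setminus E\), these sets
form a partition \(\cP\) of finite entropy, which we now fix.

If \(x\in E\), \(y\in\cP(x)\), and \(|j|\leqslant\tau(x)\), then
\[
 d(f^jx,f^jy)\leqslant r_0e^{-\tau(x)}\leqslant r(f^jx).
\]
Consequently, if an interval \(J\) contains a visit, every \(y\neq x\)
in \(\cP_J(x)\) \(r\)-follows \(x\) on \(J\). By \eqref{eq:H}, the
partition \(\cP\) is a generator, so \(h_\mu(f,\cP)=h<\infty\). Also,
\begin{equation}\label{eq:past}
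 \ell_{-i}\geqslant\chi i\quad(i\geqslant0)
 \qquad\text{for }y\in\cP_{(-\infty,0]}(x)\setminus\{x\}.
\end{equation}

Convex separation is used only through the following lemma.

\begin{lemma}[Backward cones]\label{lem:cone}
Let \(x\in X'\), let \(m\) be a visit, and let \(k>m\) and \(\kappa>0\).
If \(y\in\cP_{[m,k]}(x)\setminus\{x\}\) and
\(\ell_m\geqslant(\kappa+2\eps)(k-m)\), then
\[
 \ell_{k-i}\geqslant(\kappa+\eps)i-C_0-C(f^kx),
 \qquad0\leqslant i\leqslant k-m.
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:C} on \([m,k]\), using \(\ell_k\geqslant0\) and
\(C(f^mx)\leqslant C_0\).
\end{proof}

\subsection{Cone entropy}

For \(\kappa>0\) and an integer \(L\geqslant1\), put
\[
 \cC(\kappa,L)=\cP_{(-\infty,0]}\vee\bigvee_{i\geqslant L}f^i\cQ_{\kappa i},
\]
and define
\[
 g(\kappa,L)=H(f^{-1}\cP\mid\cC(\kappa,L)),\qquad
 g(\kappa)=\lim_{L\to\infty}g(\kappa,L).
\]
The limit is increasing in \(L\). The function \(g\) is nonincreasing,
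with values in \([0,h]\). Since the \(\cQ_t\) increase,
\begin{equation}\label{eq:increasing}
 f^{-1}\cC(\kappa,L)\supset\cC(\kappa,L)\vee f^{-1}\cP.
\end{equation}

\begin{lemma}\label{lem:ends}
If \(\kappa>\Lambda\), then \(\cC(\kappa,L)\) separates points and
\(g(\kappa)=0\). If \(\kappa<\chi\), then \(g(\kappa)=h\).
\end{lemma}
\begin{proof}
The atoms of \(f^i\cQ_{\kappa i}\) have diameter at most
\(e^{(\Lambda-\kappa)i}\), which proves the first assertion. Let
\(\kappa<\chi\). By Lemma~\ref{lem:padded} and Borel--Cantelli, there is
an almost everywhere finite measurable function \(L(x)\) with
\[
 B(f^{-i}x,e^{-\chi i})\subset\cQ_{\kappa i}(f^{-i}x),
 \qquad i\geqslant L(x).
\]
On \(\{L(x)\leqslant L\}\), the atoms of \(\cC(\kappa,L)\) and
\(\cP_{(-\infty,0]}\) coincide, by \eqref{eq:past}. Their conditional
measures then coincide almost everywhere on this set. Hence
\[
 g(\kappa,L)\geqslant\int_{\{L(x)\leqslant L\}}
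 I(f^{-1}\cP\mid\cP_{(-\infty,0]})\,d\mu\longrightarrow h.\qedhere
\]
\end{proof}

\begin{proposition}[Information of an orbit segment]\label{prop:key}
Let \(b<c\) and \(\kappa>0\), and let \(\cF_n\) be \(\sigma\)-algebras.
Suppose that, for almost every \(x\) and all large \(n\), each
\(y\in\cF_n(x)\setminus\{x\}\) admits a visit \(m\leqslant bn\) of \(x\)
with
\[
 y\in\cP_{[m,bn]}(x),\qquad \ell_m\geqslant(\kappa+2\eps)(cn-m).
\]
Then \(I(\cP_{(bn,cn]}\mid\cF_n)\lesssim(c-b)\,n\,g(\kappa)\).
\end{proposition}
\begin{proof}
Let \(\Omega_L\) be the set of \(z\in X'\) such that, for every
\(i\geqslant L\),
\[
 \dist\bigl(f^{-i}z,\,X\setminus\cQ_{\kappa i}(f^{-i}z)\bigr)
 >e^{C_0+C(z)-(\kappa+\eps)i}.
\]
Lemma~\ref{lem:padded}, with \(u=\eps i/2\), and Borel--Cantelli show
that \(\mu(\Omega_L)\to1\). For \(L'>L\), put
\[
 \cS=\cP_{[-L',0]}\vee\bigvee_{L\leqslant i\leqslant L'}f^i\cQ_{\kappa i}.
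\]

Let \(J\subset(b,c)\) be compact, \(n\) large, and \(k\in nJ\) with
\(f^kx\in\Omega_L\). Take \(y\neq x\) in
\((\cF_n\vee\cP_{(bn,k]})(x)\), with its visit \(m\). Then
\(k-m\geqslant L'\) and \(y\in\cP_{[m,k]}(x)\). By Lemma~\ref{lem:cone}
and the definition of \(\Omega_L\),
\[
 f^{k-i}y\in\cQ_{\kappa i}(f^{k-i}x),\qquad L\leqslant i\leqslant L'.
\]
Thus \(y\in(f^{-k}\cS)(x)\), and Lemma~\ref{lem:prediction} applies with
\(\Omega=\Omega_L\). As \(L'\to\infty\), the entropy
\(H(f^{-1}\cP\mid\cS)\) decreases to \(g(\kappa,L)\leqslant g(\kappa)\).
As \(L\to\infty\), the integral over \(X\setminus\Omega_L\) tends to
zero.
\end{proof}

\begin{corollary}\label{cor:cone}
Let \(b<c\) and \(\kappa>3\eps\), and put
\(\cF_n=f^{-\lfloor bn\rfloor}\cC(\kappa,L)\). Then
\[
 (c-b)\,n\,g(\kappa,L)\lesssim I(\cP_{(bn,cn]}\mid\cF_n)
 \lesssim(c-b)\,n\,g(\kappa-3\eps).
\]
Suppose also that \(\kappa'>\kappa\) and that, for almost every \(x\),
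no pair \((x,y)\) has backward rate in \([\kappa,\kappa')\). Then
\(g(\kappa)\leqslant g(\kappa'-3\eps)\).
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:comparison} with \(\cG_k=f^{-k}\cC(\kappa,L)\) and
\(\cA_k=f^{-k-1}\cP\). Take \(q_k\) to be the conditional probabilities
given \(\cF_n\vee\cP_{(bn,k]}\), which is allowed by
\eqref{eq:increasing}. The left side in that lemma is a Birkhoff sum of
\(I(f^{-1}\cP\mid\cC(\kappa,L))\). The sum on the right is
\(I(\cP_{(bn,cn]}\mid\cF_n)\). This proves the first inequality.

If \(y\in\cF_n(x)\setminus\{x\}\), then \(y\in\cP_{(-\infty,bn]}(x)\)
and the backward rate of \((x,y)\) is at least \(\kappa\). Hence
\(\ell_m\geqslant(\kappa-\eps)(cn-m)\) for all sufficiently negative
visits \(m\). Proposition~\ref{prop:key} gives the second inequality.
Under the additional assumption the backward rate is at least
\(\kappa'\), so the second inequality holds with \(\kappa'\) in place of
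\(\kappa\). Compare it with the first and let \(L\to\infty\).
\end{proof}

We discretize \(g\) at points where the loss of \(3\eps\) has little
effect. By Lemma~\ref{lem:ends},
\[
 \int_{\chi-2\delta}^\infty\bigl(g(\kappa-3\eps)-g(\kappa)\bigr)\,d\kappa=3\eps h.
\]
We can therefore choose \(\kappa_0\in[\chi-2\delta,\chi-\delta)\) so that
the numbers \(\kappa_j=\kappa_0+j\delta\) satisfy
\begin{equation}\label{eq:grid}
 \sum_{j\geqslant0}\bigl(g(\kappa_j-3\eps)-g(\kappa_j)\bigr)\leqslant3h\delta.
\end{equation}
Let \(p\) be the first index with \(\kappa_p>\Lambda\). Define
\(\sigma^u\) to be the measure with mass \(g(\kappa_{j-1})-g(\kappa_j)\)
at \(\kappa_j\), for \(1\leqslant j\leqslant p\). It has total mass
\(h\) and is supported in \([\chi-\delta,\Lambda+\delta]\).

\section{Lower bound for the information of a tube}\label{sec:lower}

Fix a continuous function \(\varphi:[a,b]\to[0,\infty)\), and write
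\[
 \cR_n=\cR_n^\varphi,\qquad \cM_n=\cP_{[an,bn]},\qquad
 w(\kappa)=\max_{a\leqslant s\leqslant b}
 \Bigl(s-b+\frac{\varphi(s)}\kappa\Bigr).
\]
The function \(w\) is nonnegative and nonincreasing. It is bounded and
Lipschitz on \([\chi/2,\infty)\). From now on, constants in
\(O(\delta)\) depend only on \(\chi\), \(h\), and an upper bound for
\(\varphi\).

\begin{proposition}[Lower bound]\label{prop:lower}
There is \(c\geqslant b\) such that
\[
 I(\cP_{(bn,cn]}\mid\cR_n\vee\cM_n)
 \lesssim n\Bigl((c-b)h-\int w\,d\sigma^u+O(\delta)\Bigr).
\]
\end{proposition}
\begin{proof}
Put \(c_j=b+w(\kappa_j+3\eps)\) for \(0\leqslant j\leqslant p\), and
\(c_{p+1}=b\). This sequence is nonincreasing. We take \(c=c_0\).

Suppose that \(c_j>c_{j+1}\), so that \(c_j>b\). A point \(s\) attaining
the maximum in \(w(\kappa_j+3\eps)\) satisfies
\(\varphi(s)=(\kappa_j+3\eps)(c_j-s)\). Hence the inequality
\(\varphi(s')>(\kappa_j+2\eps)(c_j-s')\) holds for all \(s'\) in some
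nondegenerate interval \(J\subset[a,b]\). For large \(n\), there is a
visit \(m\in nJ\). Every \(y\in\cR_n(x)\setminus\{x\}\) then has
\[
 \ell_m\geqslant n\varphi(m/n)\geqslant(\kappa_j+2\eps)(c_jn-m).
\]
Proposition~\ref{prop:key} gives
\[
 I\bigl(\cP_{(c_{j+1}n,\,c_jn]}\mid\cR_n\vee\cP_{[an,\,c_{j+1}n]}\bigr)
 \lesssim(c_j-c_{j+1})\,n\,g(\kappa_j).
\]
Sum these inequalities by the chain rule. Since \(h-g(\kappa_j)\) is the
\(\sigma^u\)-mass of \((0,\kappa_j]\), summation by parts gives
\begin{align*}
 \sum_{j=0}^p(c_j-c_{j+1})\bigl(h-g(\kappa_j)\bigr)
 &=\sum_{j=1}^p(c_j-b)\,\sigma^u(\{\kappa_j\})\\
 &=\int w(\kappa+3\eps)\,d\sigma^u(\kappa).
\end{align*}
The last integral is \(\int w\,d\sigma^u+O(\delta)\).
\end{proof}

We also need that a tube nearly determines the symbols along it.

\begin{lemma}\label{lem:middle}
If \(0<\eta<(b-a)/2\) and \(\varphi>0\) on \([a+\eta,b-\eta]\), then
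\(I(\cM_n\mid\cR_n)\lesssim2\eta hn\).
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:prediction} on \((a+\eta,b-\eta)\), with
\(\cF_n=\cR_n\), \(\Omega=X\), and \(\cS=f^{-1}\cQ_t\). Since
\(H(\cP\mid\cQ_t)\to0\) as \(t\to\infty\), the symbols in this interval
contribute \(o(n)\). By \eqref{eq:monotone} and \eqref{eq:SMB}, each of
the two remaining intervals contributes at most \(\eta hn+o(n)\).
\end{proof}

\section{Upper bound for the information of a tube}\label{sec:upper}

We keep the notation of Section~\ref{sec:lower}.

\begin{proposition}[Upper bound]\label{prop:upper}
We have
\[
 I(\cR_n\mid\cP_{(-\infty,bn]})\lesssim
 n\Bigl(\int w\,d\sigma^u+O(\delta)\Bigr).
\]
\end{proposition}
\begin{proof}
Fix \(L\), and consider the \(\sigma\)-algebras
\[
 \cF_n^0=\cP_{(-\infty,bn]},\qquad
 \cF_n^j=f^{-\lfloor bn\rfloor}\cC(\kappa_j,L)\quad(1\leqslant j\leqslant p).
\]
They increase with \(j\), and \(I(\cR_n\mid\cF_n^p)=0\) by
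Lemma~\ref{lem:ends}. For \(0\leqslant j<p\), put
\[
 t_j=w(\kappa_j-2\eps)+\eps,\qquad \cD_n^j=\cP_{(bn,\,(b+t_j)n]}.
\]

We claim that \((\cF_n^j\vee\cD_n^j)(x)\subset\cR_n(x)\) for almost
every \(x\) and all large \(n\). Let \(y\neq x\) belong to the first
atom. The backward rate of \((x,y)\) is at least \(\kappa_j\); for
\(j=0\) this follows from \eqref{eq:past}. Choose a visit \(k\) with
\[
 (b+t_j-\eps/2)n\leqslant k\leqslant(b+t_j)n.
\]
Apply Lemma~\ref{lem:cone} with \(\kappa=\kappa_j-3\eps\) and a
sufficiently negative visit \(m\). For each integer \(l\in[an,bn]\), the
definition of \(w\) gives
\begin{align*}
 \ell_l&\geqslant(\kappa_j-2\eps)(k-l)-2C_0\\
 &\geqslant n\varphi(l/n)+(\kappa_j-2\eps)\eps n/2-2C_0.
\end{align*}
Thus \(y\in B_n^{\varphi+\theta}(x)\) for \(\theta=\chi\eps/8\) and large
\(n\). The claim follows from \eqref{eq:tube-cell}.

We can now use \eqref{eq:processing}. Its right side is estimated by
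Corollary~\ref{cor:cone}. For \(\cF_n^0\) we use instead \eqref{eq:SMB}
and \(g(\kappa_0-3\eps)=h\). The result is
\[
 I(\cR_n\mid\cF_n^j)-I(\cR_n\mid\cF_n^{j+1})
 \lesssim n\,t_j\bigl(g(\kappa_j-3\eps)-g(\kappa_{j+1},L)\bigr).
\]
Sum over \(j\) and let \(L\to\infty\). Since
\(t_j=w(\kappa_{j+1})+O(\delta)\), the estimate \eqref{eq:grid} gives
\[
 \sum_{j=0}^{p-1}t_j\bigl(g(\kappa_j-3\eps)-g(\kappa_{j+1})\bigr)
 =\int w\,d\sigma^u+O(\delta).\qedhere
\]
\end{proof}

\section{Dimension formulas}\label{sec:formulas}

\subsection{The formula in metric spaces}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypotheses and the construction of \(\cP\) are symmetric under time
reversal. Applying Sections~\ref{sec:partitions}--\ref{sec:upper} to
\(f^{-1}\) gives a measure \(\sigma^s\) of mass \(h\). It also gives the
analogues of Propositions~\ref{prop:lower} and~\ref{prop:upper}, with
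\(w\) replaced by
\[
 \bar w(\kappa)=\max_{a\leqslant s\leqslant b}
 \Bigl(a-s+\frac{\varphi(s)}\kappa\Bigr).
\]
Define a measure \(\gamma_\delta\) by
\[
 \int F\,d\gamma_\delta
 =\int\frac{F(\kappa)}\kappa\,d\sigma^u(\kappa)
 +\int\frac{F(-\kappa)}\kappa\,d\sigma^s(\kappa).
\]
It does not depend on \(\varphi\), has mass at most \(4h/\chi\), and
satisfies \(\int\lambda^\pm\,d\gamma_\delta=h\). Since
\(\varphi^*(\kappa)/\kappa=w(\kappa)+b\) and
\(\varphi^*(-\kappa)/\kappa=\bar w(\kappa)-a\),
\begin{equation}\label{eq:identity}
 \int\varphi^*\,d\gamma_\delta
 =(b-a)h+\int w\,d\sigma^u+\int\bar w\,d\sigma^s.
\end{equation}

For \(\bar c\leqslant a\) and \(c\geqslant b\), write
\(\cY_n^-=\cP_{[\bar cn,an)}\) and \(\cY_n^+=\cP_{(bn,cn]}\). First
choose \(c\) and \(\bar c\) from Proposition~\ref{prop:lower} and its
time reversal. The chain rule and \eqref{eq:monotone} give
\begin{align*}
 I(\cP_{[\bar cn,cn]})\lesssim{}&I(\cR_n)+I(\cM_n\mid\cR_n)\\
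 &+I(\cY_n^+\mid\cR_n\vee\cM_n)+I(\cY_n^-\mid\cR_n\vee\cM_n).
\end{align*}
If \(\varphi>0\) on \([a+\eta,b-\eta]\), then \eqref{eq:SMB},
Lemma~\ref{lem:middle}, and \eqref{eq:identity} yield
\begin{equation}\label{eq:lower}
 I(\cR_n)\gtrsim n\Bigl(\int\varphi^*\,d\gamma_\delta-2\eta h-O(\delta)\Bigr).
\end{equation}

Next take \(c=-\bar c\) very large. By \eqref{eq:H} and
\eqref{eq:tube-cell}, we have \(\cP_{[\bar cn,cn]}(x)\subset\cR_n(x)\)
for almost every \(x\) and all large \(n\). Put
\(\cF_n=\cP_{(-\infty,bn]}\) and \(\cG_n=\cP_{[an,\infty)}\). Then
\begin{align*}
 I(\cR_n)&\leqslant I(\cR_n\vee\cM_n)
 \approx I(\cP_{[\bar cn,cn]})-I(\cY_n^+\vee\cY_n^-\mid\cR_n\vee\cM_n)\\
 &\lesssim I(\cP_{[\bar cn,cn]})
 -I(\cY_n^+\mid\cR_n\vee\cF_n)-I(\cY_n^-\mid\cR_n\vee\cG_n).
\end{align*}
By the chain rule,
\[
 I(\cY_n^+\mid\cR_n\vee\cF_n)\geqslant I(\cY_n^+\mid\cF_n)-I(\cR_n\mid\cF_n),
\]
and likewise for \(\cY_n^-\) and \(\cG_n\). Using \eqref{eq:SMB} and
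Proposition~\ref{prop:upper} in both time directions, we obtain
\begin{equation}\label{eq:upper}
 \begin{aligned}
 I(\cR_n)&\lesssim(b-a)hn+I(\cR_n\mid\cF_n)+I(\cR_n\mid\cG_n)\\
 &\lesssim n\Bigl(\int\varphi^*\,d\gamma_\delta+O(\delta)\Bigr).
 \end{aligned}
\end{equation}

Let \(\psi\) be as in (2). Given small \(\eta>0\), choose
\(0<\theta<\eta\) with \(\psi>\theta\) on \([a+\eta,b-\eta]\). By
\eqref{eq:tube-cell}, for almost every \(x\) and all large \(n\),
\[
 \cR_n^{\psi+\theta}(x)\subset B_n^\psi(x)\subset\cR_n^{(\psi-\theta)^+}(x).
\]
Apply \eqref{eq:upper} and \eqref{eq:lower}, and let \(\eta\downarrow0\).
Almost everywhere, the upper and lower limits of
\(-n^{-1}\log\mu(B_n^\psi(x))\) are both within \(O(\delta)\) of
\(\int\psi^*\,d\gamma_\delta\).

Choose a sequence \(\delta\downarrow0\) along which \(\gamma_\delta\)
converges weakly, and call the limit \(\gamma\). It is supported in
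\(\{\chi\leqslant|\lambda|\leqslant\Lambda\}\). This proves
\eqref{eq:tube} and the entropy identities in \eqref{eq:LY}. The
functions \(\psi(s)=\alpha|s|\) on \([0,1]\) and on \([-1,0]\) show that
\eqref{eq:tube} determines \(\int(\alpha\pm\lambda)^+\,d\gamma\) for all
\(\alpha>0\). Taking two distributional derivatives in \(\alpha\) shows
that \(\gamma\) is unique.

For the constant function \(\psi=K\) on \([0,1]\), the limit in
\eqref{eq:tube} is \(K\gamma(\R)+h\), and
\[
 B(x,e^{-(K+\Lambda)n})\subset B_n^K(x)\subset B(x,e^{-Kn}).
\]
Almost everywhere, the lower and upper pointwise dimensions therefore
lie between \((K\gamma(\R)+h)/(K+\Lambda)\) and \((K\gamma(\R)+h)/K\).
Letting \(K\to\infty\) proves (1).

For (3), let \(0<s<t<\infty\) with \((s,t)\cap\Sigma=\varnothing\). For
small \(\delta\), Corollary~\ref{cor:cone} shows that \(g\) is constant
on \((s,t-3\eps]\). Hence \(\gamma_\delta\) gives no mass to
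\((s+\delta,t-3\eps]\), and \(\gamma((s,t))=0\). Time reversal treats
the negative axis.
\end{proof}

\subsection{A criterion for convex separation}\label{sec:criterion}

A Borel function \(K\geqslant1\) is \emph{tempered} if
\(n^{-1}\log K(f^nx)\to0\) almost everywhere as \(n\to\pm\infty\). This
holds whenever \(\log K\circ f-\log K\) is bounded, since the limit then
exists by Birkhoff's theorem and vanishes by recurrence. A tempered
\(K\) is dominated by \(\sup_{n\in\Z}e^{-\eta|n|}K\circ f^n\), whose
logarithm changes by at most \(\eta\) under \(f\). In particular there
is a radius function \(r\leqslant1/K\). Conversely, \(1/r\) is tempered
for every radius function \(r\).

Let \(A(x):E_x\to E_{fx}\) be a measurable cocycle of isomorphisms of
normed spaces over \(\R\) or another local field, with
\(\|A(x)^{\pm1}\|\) bounded. We say that \(A\) \emph{has spectrum in} a
compact set \(\Sigma\subset\R\) if the following holds for every
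\(\eps>0\). There are a finite measurable invariant splitting
\(E_x=\bigoplus_iE_x^i\), with continuous projections, and pairwise
disjoint intervals \([\alpha_i,\beta_i]\) of length at most \(\eps\),
each meeting \(\Sigma\), such that almost everywhere
\[
 \limsup_{n\to\infty}\frac1n\log\|A^n|_{E^i_x}\|\leqslant\beta_i,\qquad
 \limsup_{n\to\infty}\frac1n\log\|A^{-n}|_{E^i_x}\|\leqslant-\alpha_i.
\]
In finite dimension, \(A\) has spectrum in its set of Lyapunov
exponents, by Oseledets' theorem \cite{Oseledets}. For local fields see
\cite{Raghunathan} and \cite[Section~V.2]{Margulis}.

\begin{proposition}[Linearization]\label{prop:criterion}
Let \(A\) have spectrum in \(\Sigma\). Suppose that there are constants
\(W,\beta>0\), a tempered function \(K\), and maps \(\Phi_x:X\to E_x\)
such that, for almost every \(x\) and all \(y\) with
\(d(x,y)\leqslant1/K(x)\),
\begin{gather}
 K(x)^{-1}d(x,y)^W\leqslant|\Phi_x(y)|\leqslant K(x)\,d(x,y)^W,\label{eq:L1}\\
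 |\Phi_{fx}(fy)-A(x)\Phi_x(y)|\leqslant K(x)\,d(x,y)^{W+\beta}.\label{eq:L2}
\end{gather}
Then \(\mu\) has convex separation, and the set \(\Sigma/W\) satisfies
the condition on rates in Theorem~\ref{thm:main}\textup{(3)}. If
\(0\notin\Sigma\), then \(\mu\) is also metrically hyperbolic.
\end{proposition}
\begin{proof}
Fix \(\eps>0\) and a corresponding splitting into \(q\) blocks, with the
intervals in increasing order. Choose \(0<\eta\leqslant\eps/3\) so that
the intervals \([\alpha_i-3\eta,\beta_i+3\eta]\) are still disjoint. Put
\(e_i(n)=(\beta_i+\eta)n\) for \(n\geqslant0\), and
\(e_i(n)=(\alpha_i-\eta)n\) for \(n\leqslant0\). Take \(K_1\geqslant qK\)
whose logarithm changes by at most \(\eta\) under \(f\). For
\(v=\sum v^i\) with \(v^i\in E_x^i\), define the Lyapunov norm
\[
 \|v\|_x=K_1(x)\max_i\sup_{n\in\Z}e^{-e_i(n)}|A^n(x)v^i|.
\]
On \(E^i\), the map \(A\) multiplies this norm by a factor between
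\(e^{\alpha_i-2\eta}\) and \(e^{\beta_i+2\eta}\). Moreover,
\[
 K(x)|v|\leqslant\|v\|_x\leqslant K_2(x)|v|,
\]
where \(K_2(x)<\infty\) is the best constant. Since \(A^{\pm1}\) is
bounded in both norms, \(K_2\) is tempered.

Let \(\theta>0\). By \eqref{eq:L1} and \eqref{eq:L2}, there is a radius
function \(r\) such that \(d(x,y)\leqslant r(x)\) implies
\begin{gather}
 d(x,y)^W\leqslant\|\Phi_x(y)\|_x\leqslant K(x)K_2(x)\,d(x,y)^W\leqslant1,
 \label{eq:gauge}\\
 \|\Phi_{fx}(fy)-A(x)\Phi_x(y)\|_{fx}\leqslant\theta\,\|\Phi_x(y)\|_x.\notag
\end{gather}
Suppose that \(y\) \(r\)-follows \(x\) on \([0,n]\). Put
\(v_j=\Phi_{f^jx}(f^jy)\) and \(N_j=\|v_j\|\), and choose an index
\(i_j\) with \(\|v_j^{i_j}\|=N_j\). If \(\theta\) is small enough, then
for \(0\leqslant j<n\),
\[
 \|v_{j+1}^i\|\leqslant e^{\beta_i+3\eta}N_j\quad\text{for all }i,\qquad
 \|v_{j+1}^{i_j}\|\geqslant e^{\alpha_{i_j}-3\eta}N_j.
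\]
It follows that \(i_{j+1}\geqslant i_j\) and that
\begin{equation}\label{eq:increments}
 \alpha_{i_j}-\eps\leqslant\log(N_{j+1}/N_j)\leqslant\beta_{i_{j+1}}+\eps.
\end{equation}
Fix \(k\in[0,n]\) and \(\lambda\in\Sigma\cap[\alpha_{i_k},\beta_{i_k}]\).
Summing \eqref{eq:increments} on each side of \(k\) gives
\begin{equation}\label{eq:support-line}
 \begin{aligned}
 \log N_k&\leqslant\log N_0+(\lambda+2\eps)k,\\
 \log N_k&\leqslant\log N_n-(\lambda-2\eps)(n-k).
 \end{aligned}
\end{equation}
Average these inequalities with weights \((n-k)/n\) and \(k/n\). The
terms containing \(\lambda\) cancel, and the remaining error is at most
\(4\eps\min\{k,n-k\}\). By \eqref{eq:gauge}, this is \eqref{eq:C} with
\(4\eps/W\) in place of \(\eps\) and \(C=W^{-1}\log(KK_2)\).

Suppose that \(\lambda_0=\dist(0,\Sigma)>0\), and take
\(\eps\leqslant\lambda_0/4\). Since \(N_0,N_n\leqslant1\), one of the
inequalities \eqref{eq:support-line}, chosen according to the sign of
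\(\lambda\), gives \eqref{eq:H} with \(\chi=\lambda_0/(2W)\).

Finally, suppose that \((x,y)\) has positive backward rate. Since
\(1/r\) is tempered, \(y\) \(r\)-follows \(x\) on some interval
\((-\infty,m]\). The monotone sequence \(i_j\) is eventually constant as
\(j\to-\infty\). By \eqref{eq:gauge} and \eqref{eq:increments}, \(W\)
times the backward rate is within \(2\eps\) of \(\Sigma\). As \(\eps\) is
arbitrary, it belongs to \(\Sigma\). Forward rates are treated in the
same way.
\end{proof}

For a \(C^{1+\beta}\) diffeomorphism of a closed Riemannian manifold,
the proposition applies with \(A=Df\), \(W=1\), and
\(\Phi_x=\exp_x^{-1}\) near \(x\).

\subsection{Carnot--Carath\'eodory distances}

Let \(d\) be the Carnot--Carath\'eodory distance. By compactness, there
is \(s\) such that brackets of length at most \(s\) span every tangent
space. For \(k\geqslant0\), let \(\mathfrak I_k(x)\) be the space of
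\(u\in C^\infty(M)\) with \(u(y)=O(d(x,y)^k)\) as \(y\to x\). We use
three standard facts.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item A suitably scaled Riemannian distance \(d_0\) satisfies
\(K^{-1}d_0\leqslant d\leqslant d_0^{1/s}\) for some constant
\(K\geqslant1\) \cite{NSW}.
\item A function \(u\) lies in \(\mathfrak I_k(x)\) if and only if
\(V_{i_1}\cdots V_{i_j}u(x)=0\) for all \(0\leqslant j<k\) and all
indices \cite[Proposition~4.10]{Bellaiche}.
\item Near each \(x\) there are smooth coordinates \(z_i\), and integers
\(1\leqslant\nu_i\leqslant s\), such that \(d(x,\cdot)\) is comparable to
\(\max_i|z_i|^{1/\nu_i}\) \cite[Theorem~7.34]{Bellaiche}.
\end{enumerate}
No uniformity in \(x\) is needed in (c). On the other hand, integrating
(b) repeatedly along horizontal curves gives the uniform bound
\begin{equation}\label{eq:Taylor}
 |u(y)|\leqslant K_k\|u\|_{C^k}\,d(x,y)^k,\qquad u\in\mathfrak I_k(x),
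\end{equation}
with \(K_k\) independent of \(x\) and \(y\).

\begin{proof}[Proof of Theorem~\ref{thm:CC}]
By (a), \((M,d)\) is compact and has finite upper box dimension. The
fields \(f_*^{\pm1}V_i\) are combinations of the \(V_j\) with bounded
coefficients, so \(f\) is bi-Lipschitz for \(d\). By
Proposition~\ref{prop:criterion}, \eqref{eq:H} holds for \(d_0\), with
some \(r\) and \(\chi\). By (a), it holds for \(d\) with \(r/K\) and
\(\chi/s\). It remains to prove \eqref{eq:L1} and \eqref{eq:L2} for a
finite-dimensional cocycle.

Put \(W=s!\). Embed \(M\) in a Euclidean space, and let \(\mathcal V\)
be the space of restrictions to \(M\) of polynomials of degree at most
\(W\), with a fixed inner product. At each point, \(\mathcal V\) maps
onto the space of \(W\)-jets, with a right inverse that is bounded
uniformly over \(M\). Let \(F_x\) be the orthogonal complement of
\(\mathcal V\cap\mathfrak I_{W+1}(x)\) in
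\(\mathcal V\cap\mathfrak I_W(x)\). By (b), \(F_x\) is a Borel function
of \(x\).

A function with zero \(W\)-jet at \(x\) lies in \(\mathfrak I_{W+1}(x)\).
Hence
\[
 \mathfrak I_W(x)=F_x\oplus\mathfrak I_{W+1}(x),
\]
and the projection \(\pi_x\) onto \(F_x\) satisfies
\(|\pi_xu|=O(\|u\|_{C^W})\), uniformly in \(x\). Since \(f\) is smooth
and bi-Lipschitz, composition with \(f\) maps \(\mathfrak I_k(fx)\) onto
\(\mathfrak I_k(x)\). Thus \(u\mapsto\pi_x(u\circ f)\) is an isomorphism
\(F_{fx}\to F_x\), with inverse \(u\mapsto\pi_{fx}(u\circ f^{-1})\).
Both maps are uniformly bounded.

Put \(E_x=F_x^*\), and let \(A(x):E_x\to E_{fx}\) be the adjoint of this
isomorphism. Let \(\Phi_x(y)\in E_x\) be evaluation at \(y\). For
\(u\in F_{fx}\),
\[
 \bigl\langle\Phi_{fx}(fy)-A(x)\Phi_x(y),\,u\bigr\rangle
 =\bigl(u\circ f-\pi_x(u\circ f)\bigr)(y).
\]
The function on the right lies in \(\mathfrak I_{W+1}(x)\) and has
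\(C^{W+1}\) norm \(O(|u|)\). By \eqref{eq:Taylor}, the estimate
\eqref{eq:L2} holds for all \(x,y\), with \(\beta=1\) and a uniform
constant. The upper bound in \eqref{eq:L1} also follows from
\eqref{eq:Taylor}.

For the lower bound, consider
\[
 m(x)=\inf_{y\neq x}\Bigl(\frac{|\Phi_x(y)|}{d(x,y)^W}+d(x,y)\Bigr).
\]
This function is Borel, since the infimum can be taken over a countable
dense set. By (c), the functions \(z_i^{W/\nu_i}\), cut off away from
\(x\), lie in \(\mathfrak I_W(x)\). Decomposing them by \(\pi_x\) shows
that, near \(x\) and with constants depending on \(x\),
\[
 d(x,y)^W=O\bigl(\max_i|z_i(y)|^{W/\nu_i}\bigr)
 =O\bigl(|\Phi_x(y)|+d(x,y)^{W+1}\bigr).
\]
Hence \(m(x)>0\). The ratio \(m(fx)/m(x)\) is bounded above and below,
because \(f\) is bi-Lipschitz, \(A^{\pm1}\) is bounded, and
\eqref{eq:L2} is uniform. Therefore \(\max\{1,1/m\}\) is tempered. For
\(d(x,y)\leqslant m(x)/2\), we have
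\(|\Phi_x(y)|\geqslant\frac12m(x)\,d(x,y)^W\). This proves
\eqref{eq:L1}.

Proposition~\ref{prop:criterion} and Theorem~\ref{thm:main} now apply.
The measure \(\gamma\) is carried by the finitely many Lyapunov
exponents of \(A\), divided by \(W\).
\end{proof}

\subsection{Damped waves and local fields}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
The maps \(f^{\pm1}\) are Lipschitz on the compact set \(X\). By
Ma\~n\'e's theorem \cite{ManeDim}, a compact invariant set on which the
derivative is the sum of a contraction and a compact operator has finite
upper box dimension. With \(A=Df\) and \(\Phi_x(y)=y-x\), Taylor's
formula gives \eqref{eq:L1} and \eqref{eq:L2} for \(W=\beta=1\). It
remains to find the spectrum of \(A\).

We use the multiplicative ergodic theorem of Thieullen \cite{Th87}; see
also \cite{LL}. Consider a norm-continuous cocycle of isomorphisms, and
let \(t\) exceed the exponential growth rate of its norm modulo compact
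operators. The theorem gives a measurable invariant splitting
\(\cH=G_1\oplus\dots\oplus G_k\oplus F\) into closed subspaces. Each
\(G_i\) is finite dimensional, with a single two-sided exponent
\(\lambda_i>t\). The norm of the cocycle on \(F\) grows at rate at most
\(t\).

By \eqref{eq:damped}, \(A^n\) is \(c^n\) times an orthogonal operator,
modulo compact operators, for every \(n\in\Z\). Apply the theorem to
\(A\) with \(t=\log c+\eps/2\). Apply it also to the inverse cocycle
with \(t=-\log c+\eps/2\), obtaining
\(\cH=G'_1\oplus\dots\oplus G'_l\oplus F'\). Under \(A\), the spaces
\(G'_j\) have exponents below \(\log c-\eps/2\), so they lie in \(F\).
Hence
\[
 \cH=\bigoplus_iG_i\oplus(F\cap F')\oplus\bigoplus_jG'_j.
\]
Assign to \(F\cap F'\) the interval \([\log c-\eps/2,\log c+\eps/2]\),
and to each other block its exponent. These intervals are disjoint.
Thus \(A\) has spectrum in the compact set \(\Sigma\) consisting of
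\(\log c\) and all exponents arising in this way. Since \(\mu\) is
hyperbolic and \(\log c<0\), we have \(0\notin\Sigma\). Apply
Proposition~\ref{prop:criterion} and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
Compact subsets of \(\mathbb K^N\) have finite upper box dimension. The
maps \(f^{\pm1}\) are locally given by convergent power series. They are
therefore Lipschitz on \(X\), and \eqref{eq:L1} and \eqref{eq:L2} hold
with \(A=Df\), \(\Phi_x(y)=y-x\), and \(W=\beta=1\). Apply
Proposition~\ref{prop:criterion}, with \(\Sigma\) the set of Lyapunov
exponents, and then Theorem~\ref{thm:main}.
\end{proof}

\end{document}
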